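# Bethe Ansatz for the Yangian of the Queer Lie Superalgebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rational $R$-matrix of the queer Lie superalgebra $\mathfrak q_N$ defines an integrable spin chain. We determine its spectrum for every $N$, every length, every diagonal twist and all values of the inhomogeneities. We construct a commutative subalgebra of the Yangian $\mathrm Y(\mathfrak q_N)$ which contains the transfer matrix. On each isotypic component of the chain, its image is the algebra of functions on a product of Schubert cells of Lagrangian Grassmannians. The eigenvalues correspond bijectively to the solutions of one Wronskian equation, and their multiplicities are given by Schur $Q$-functions. For the self-adjoint homogeneous chain all the solutions are simple.

## 1. Introduction

All spaces and algebras below are complex, and tensor products of $\mathbb Z_2$-graded objects obey the sign rule. Let $V=\mathbb C^{N|N}$ have even basis vectors $e_1,\dots,e_N$ and odd basis vectors $e_{-1},\dots,e_{-N}$. Write $\bar a$ for the degree of $e_a$ and $E_{ab}$ for the matrix units. Put
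$$P=\sum_{a,b}E_{ab}\otimes E_{ba}\,(-1)^{\bar b},\qquad J=\sum_aE_{a,-a}\,(-1)^{\bar a}.$$
Subscripts will show the tensor factors on which an operator acts. Thus the $P_{ij}$ are the graded transpositions, and for $i\ne j$
$$J_i^2=-1,\qquad J_iJ_j=-J_jJ_i,\qquad P_{ij}J_i=J_jP_{ij}.$$
The operators on $V$ which supercommute with $J$ form the queer Lie superalgebra $\mathfrak q_N$. Nazarov [N2] defined its Yangian $\mathrm Y(\mathfrak q_N)$ by means of the solution
$$R(u,v)=1-\frac P{u-v}+\frac{PJ_1J_2}{u+v}\tag{1.1}$$
of the quantum Yang–Baxter equation.

This solution gives an integrable spin chain. Choose *inhomogeneities* $z_1,\dots,z_n\in\mathbb C$ and a *twist* $G$, acting by $Ge_{\pm a}=g_ae_{\pm a}$ with $g_a\neq0$. The *transfer matrices*
$$t(u)=\operatorname{str}_0\bigl(G_0\,R_{01}(u,z_1)\cdots R_{0n}(u,z_n)\bigr)\tag{1.2}$$
are commuting operators on $V^{\otimes n}$. When $G=1$ and all the $z_i$ equal one number $z\ne0$, they generate the Hamiltonian
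$$\mathsf H=\sum_{i\in\mathbb Z/n}\Bigl(P_{i,i+1}-\frac{J_iJ_{i+1}}{2z}\Bigr).\tag{1.3}$$
It is a one-parameter deformation of the $\mathfrak{gl}_{N|N}$ Heisenberg chain, and is self-adjoint for imaginary $z$. The basic problem is to find the spectrum of these operators.

For $\mathfrak{gl}_N$ and $\mathfrak{gl}_{M|N}$, eigenvalues were obtained by the nested Bethe ansatz in [KR] and [K]. Completeness, in the form of a bijection with the solutions of a Wronskian equation, was proved by Mukhin, Tarasov and Varchenko [MTV] and by Chernyak, Leurent and Volin [CLV] respectively. For later work on $\mathrm Y(\mathfrak q_N)$ see [PS] and [CW]. When $N=1$ the operator (1.3) is quadratic in fermions. For $N>1$, to our knowledge, neither the eigenvalues of (1.2) nor Bethe equations for them have been found. The usual method meets two obstacles. The function (1.1) does not depend on $u-v$ alone, and the highest weight space of the chain has dimension $2^n$ rather than one.

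Here is the answer for $G=1$. Let $\lambda_1>\dots>\lambda_l>0$ be a partition of $n$ with $l\le N$. Take a column $f(\sigma)$ of polynomials of degrees $\lambda_1-1,\dots,\lambda_l-1$, and an $l\times l$ polynomial matrix $W(\sigma)$ such that
$$W(\sigma+\tfrac12)-W(\sigma-\tfrac12)=\sigma\,f(-\sigma)f(\sigma)^{T},\qquad W(-\sigma)=W(\sigma)^T.\tag{1.4}$$
The Bethe equations are the single condition
$$\det W(\sigma)=\mathrm{const}\cdot\prod_{i=1}^n\bigl(\sigma^2-z_i^2-\tfrac14\bigr),\tag{1.5}$$
and the corresponding eigenvalue of $t(u)$ is
$$-u\,f(\tfrac12+\sigma)^T\,W(\sigma)^{-1}f(\tfrac12-\sigma),\qquad \sigma^2=u^2+\tfrac14 .\tag{1.6}$$
For example, let $\lambda=(2)$ and $f=\sigma-c$. Then (1.5) reads $2c^2=z_1^2+z_2^2$. The residue of (1.6) at $u=z_1$ gives the two eigenvalues $1+2c/(z_1^2-z_2^2)$ of $R(z_1,z_2)$.

The purpose of this article is to prove that this description is exact. For all $z_1,\dots,z_n$, every solution gives an eigenvalue and every eigenvalue arises in this way. Up to a change of basis, the pairs $(f,W)$ obeying (1.4) form a Schubert cell of a Lagrangian Grassmannian. A simple solution of (1.5) accounts for an eigenspace whose character is the Schur function $Q_\lambda$. So the chain links the appearance of these functions in the representation theory of $\mathfrak q_N$ [S] with their appearance in Lagrangian Schubert calculus [Pr].

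Several ideas come from the general linear case. The form of the main theorem, the treatment of the $z_i$ as variables, and the action of the symmetric group by $R$-matrices follow [MTV]. Widely separated inhomogeneities, and a difference equation like the first one in (1.4), are used in [CLV]. The link between eigenvalues and classical tau functions, with a prototype of (2.6) below, is found in [AKLTZ], [GZZ] and [TZZ]. Our tau functions are solitons of the BKP hierarchy [DJKM]. We read a subspace off the poles of a Baker function in the manner of Wilson [W].

In Section 2 we define the Bethe subalgebra of $\mathrm Y(\mathfrak q_N)$. In Section 3 we study the equation (1.5), for any twist. In Section 4 we obtain a solution of it from each eigenvalue of a generic chain. In Section 5 we prove the main result, Theorem 5.1. We then deduce the nested Bethe equations, the spectrum of (1.3), and the spectrum of the Gaudin model.

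## 2. Definition of the Bethe subalgebra

The algebra $\mathrm Y(\mathfrak q_N)$ is generated by the coefficients of the series $T_{ab}(u)=\delta_{ab}+\sum_{m\ge1}T^{(m)}_{ab}u^{-m}$. With $T(u)=\sum E_{ab}\otimes T_{ab}(u)$, the relations are
$$R(u,v)\,T_1(u)T_2(v)=T_2(v)T_1(u)\,R(u,v),\qquad T_{ab}(-u)=T_{-a,-b}(u).$$
Regard $z=(z_1,\dots,z_n)$ as variables. The assignment $T(u)\mapsto R_{01}(u,z_1)\cdots R_{0n}(u,z_n)$ defines a homomorphism
$$\pi_n:\mathrm Y(\mathfrak q_N)\to\operatorname{End}(V)^{\otimes n}[z].$$
By [N2, Proposition 2.2], only zero lies in the kernels of all the $\pi_n$. The transfer matrix $t(u)$ is the image of $\sum_{a>0}g_a\,(T_{aa}(u)-T_{aa}(-u))$. Since $R(u,v)$ commutes with $G\otimes G$, the defining relations give $[t(u),t(v)]=0$.

Put $\varphi(u,v)=1-(u-v)^{-2}-(u+v)^{-2}$. From (1.1) we get
$$R_{12}(u,v)R_{21}(v,u)=\varphi(u,v),\quad J_1R(u,v)J_1^{-1}=R(-u,v),\quad J_2R(u,v)J_2^{-1}=R(u,-v).\tag{2.1}$$
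Abbreviate $R_{ij}=R_{ij}(z_i,z_j)$, and let
$$S_i(z)=(z_{i+1}-z_i)\,R_{i,i+1}P_{i,i+1}=1+(z_{i+1}-z_i)\Bigl(P_{i,i+1}-\frac{J_iJ_{i+1}}{z_i+z_{i+1}}\Bigr).\tag{2.2}$$
Let $z^{(i)}$ be $z$ with $z_i$ and $z_{i+1}$ exchanged. Let $z^{[i]}$ be $z$ with the sign of $z_i$ changed. A rational function $A(z)$ with values of $\mathbb Z_2$-degree zero in $\operatorname{End}(V)^{\otimes n}$ will be called *covariant* if for all $i$
$$A(z)\,S_i(z)=S_i(z)\,A(z^{(i)}),\qquad J_i\,A(z)\,J_i^{-1}=A(z^{[i]}).\tag{2.3}$$
By the Yang–Baxter equation and (2.1), the image under $\pi_n$ of any element of $\mathbb Z_2$-degree zero is covariant. Now put
$$H_i=R_{i,i+1}\cdots R_{in}\,G_i\,R_{i1}\cdots R_{i,i-1}.$$

**Proposition 2.1.** *We have*
$$t(u)=-\sum_{i=1}^n\frac{2u\,H_i}{u^2-z_i^2}.\tag{2.4}$$

*Proof.* Conjugation by $J_0$ changes the sign of the supertrace, so $t(-u)=-t(u)$ by (2.1). The function $t(u)$ vanishes at infinity and has only simple poles, at the points $\pm z_i$. Since $\operatorname{str}_0P_{0i}=1$, its residue at $z_i$ is $-H_i$. $\square$

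Hence the $H_i$ commute. They also satisfy (2.3), except that the first relation interchanges $H_i$ and $H_{i+1}$. For $I\subset\{1,\dots,n\}$ put
$$H_I=\prod_{i\in I}H_i\prod_{i<j,\ i,j\in I}\varphi(z_i,z_j)^{-1},$$
and introduce the generating functions
$$\tau(y)=\sum_I(-y)^{|I|}H_I,\qquad \tau(s,y)=\sum_I(-y)^{|I|}H_I\prod_{i\in I}\frac{s(s-1)-z_i^2}{s(s+1)-z_i^2}.\tag{2.5}$$
By *coefficients* we will mean those of the expansion in $y$ and $s^{-1}$. Note that $\tau(\infty,y)=\tau(y)$.

**Proposition 2.2.** *The coefficients of $\tau(s,y)$ are covariant polynomials in $z$. Moreover,*
$$\tau(y)=(1-yG_1)\cdots(1-yG_n).\tag{2.6}$$

*Proof.* A coefficient has the form $A=\sum_{|I|=k}F(z_I)H_I$, where $F$ is a symmetric polynomial in the squares of $k$ variables. So it is covariant. Its poles can lie only on the hypersurfaces $z_i=\pm z_j$ and $\varphi(z_i,z_j)=0$.

First take $\{i,j\}=\{1,2\}$. By (2.1),
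$$H_2H_1\,\varphi(z_1,z_2)^{-1}=R_{23}\cdots R_{2n}\,G_2\,R_{13}\cdots R_{1n}\,G_1 .$$
This product, and each of $H_3,\dots,H_n$, is regular at the generic points of our hypersurfaces. So $A$ has no pole along $\varphi(z_1,z_2)=0$, and at most simple poles along $z_1=\pm z_2$. On the hyperplane $z_1=z_2$ we have $S_1=1$. The first relation (2.3) then shows that the residue there equals its own negative, so it vanishes. The second relation removes the pole along $z_1=-z_2$.

Any pair $i<j$ can be moved to $1,2$ by adjacent transpositions which never exchange the two members of the pair. The corresponding operators $S_k^{\pm1}$ are regular at the generic points of the hypersurfaces concerned. So by (2.3) the function $A$ has no poles.

When $z$ tends to infinity along a generic ray, $H_I$ tends to $\prod_{i\in I}G_i$. Therefore the polynomial $\tau(y)$ is constant in $z$ and is given by (2.6). $\square$

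**Theorem 2.3.** *There is a unique series $\psi(s,y)\in\mathrm Y(\mathfrak q_N)[[s^{-1},y]]$ such that*
$$\pi_n\bigl(\psi(s,y)\bigr)=\tau(s,y)\,\tau(y)^{-1}$$
*for every $n$. Its coefficients commute with each other.*

*Proof.* Uniqueness and commutativity hold because the $\pi_n$ are jointly faithful. For existence it suffices to lift each coefficient of $\tau(s,y)$.

Consider sequences $(A_n)_{n\ge0}$ of rational functions, with $A_n$ valued in $\operatorname{End}(V)^{\otimes n}$. Expand each $A_n$ at infinity into components $A_n^d$, homogeneous of degree $d$ in $z$. Call the sequence *local* if the degrees which occur are bounded above, and for every $d$ there are finitely many functions $a_m$, independent of $n$, with
$$A^d_n=\sum_m\ \sum_{i_1<\dots<i_m}a_m(z_{i_1},\dots,z_{i_m})_{i_1\dots i_m}.$$
Local sequences form an algebra, which contains the images of the generators of $\mathrm Y(\mathfrak q_N)$. It also contains each coefficient of $\tau(s,y)$. Indeed, $R_{ij}-1$ and $\varphi^{-1}-1$ have negative degree. So a term of a given degree involves a bounded number of tensor factors, and depends only on their relative order.

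We show by induction on the top degree $d$ that every local sequence of covariant polynomials is the image of one element of $\mathrm Y(\mathfrak q_N)$. Let $\mathfrak g\subset\operatorname{End}(V)[u]$ be the span of the elements
$$E_{ab}\,u^m+E_{-a,-b}\,(-u)^m.\tag{2.7}$$
It is a unital associative algebra. The top degree part of (2.3) says that $A_n^d$ is a supersymmetric tensor in $\mathfrak g^{\otimes n}$. By inclusion and exclusion, each $a_m$ is a supersymmetric tensor in $\mathfrak g^{\otimes m}$. So $A_n^d$ is a linear combination, independent of $n$, of sums
$$\sum X^{(1)}_{i_1}\cdots X^{(m)}_{i_m},\qquad X^{(k)}\in\mathfrak g,$$
over pairwise distinct indices. Such a sum differs from the product of the sums $\sum_iX^{(k)}_i$ by similar sums with smaller $m$. Thus $A_n^d$ is a polynomial, independent of $n$, in the sums $\sum_iX_i$ with $X\in\mathfrak g$.

For $X$ given by (2.7), the sum $\sum_iX_i$ is up to sign the top component of $\pi_n(T_{ba}^{(m+1)})$. Subtracting the image of the corresponding polynomial in the generators lowers $d$. $\square$

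The coefficients of $\psi(s,y)$ generate the *Bethe subalgebra* $\mathrm B\subset\mathrm Y(\mathfrak q_N)$, which depends on $G$. By (2.4) and (2.5), the coefficient of $y$ in $\pi_n(\psi(s,y))$ is
$$\sum_{i=1}^n\frac{2s\,H_i}{s(s+1)-z_i^2}=-\frac su\,t(u),\qquad u^2=s(s+1).\tag{2.8}$$
So $\mathrm B$ contains the transfer matrix. For generic values of $z$, the image of $\mathrm B$ is generated by $t(u)$ alone.

## 3. Wronski map on the Schubert cells

Call the distinct eigenvalues $\kappa$ of $G$ *colours*. Fix their logarithms, so that $\kappa^\sigma$ is defined. A *shape* $\lambda$ is a family of strict partitions $\lambda^\kappa$, one for each colour. List all their parts as $\lambda_1,\dots,\lambda_l$ in any order. Let $\kappa_a$ be the colour of $\lambda_a$, and write $a\sim b$ if $\kappa_a=\kappa_b$. Let $n=|\lambda|$ be the sum of all the parts. Put
$$d_\lambda=2^{\,n-l}\,\frac{n!}{\lambda_1!\cdots\lambda_l!}\prod_{a\sim b,\ \lambda_a>\lambda_b}\frac{\lambda_a-\lambda_b}{\lambda_a+\lambda_b}.$$

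Let $\Omega_\lambda$ be the set of solutions $\omega=(f,W)$ of (1.4) of the form
$$f_a(\sigma)=\kappa_a^\sigma\,q_a(\sigma),\qquad W_{ab}(\sigma)=\kappa_a^{-\sigma}\kappa_b^{\sigma}\,w_{ab}(\sigma).$$
Here $q_a$ and $w_{ab}$ are polynomials. We require $q_a$ to be monic of degree $\lambda_a-1$, and to contain no term $\sigma^{\lambda_b-1}$ with $b\sim a$ and $b\ne a$.

If $a\not\sim b$, the difference equation determines $w_{ab}$, and its degree is $\lambda_a+\lambda_b-1$. If $a\sim b$, it determines $w_{ab}$ up to a constant, and
$$w_{ab}(\sigma)=\frac{(-1)^{\lambda_a-1}}{\lambda_a+\lambda_b}\,\sigma^{\lambda_a+\lambda_b}+\text{lower terms}.\tag{3.1}$$
The matrix $W(-\sigma)^T$ obeys the same difference equation as $W(\sigma)$. So the second condition in (1.4) says only that $w_{ab}(0)=w_{ba}(0)$ for $a\sim b$. These constants and the free coefficients of the $q_a$ are coordinates which identify $\Omega_\lambda$ with $\mathbb C^n$.

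For each colour we have thus chosen a subspace in a space $E$ of polynomials of bounded degree, together with a symmetric bilinear form on that subspace. This is the same as a Lagrangian subspace of $E\oplus E^*$. Prescribing the degrees singles out a Schubert cell. So $\Omega_\lambda$ is a product of Schubert cells of Lagrangian Grassmannians.

By (3.1) and Cauchy's determinant formula, $\det W(\sigma)$ is an even polynomial of degree exactly $2n$, whose leading coefficient does not depend on $\omega$. Let $\operatorname{Wr}_\omega(\sigma)$ be the corresponding monic polynomial. We say that $\omega$ *lies over* $z\in\mathbb C^n$ if (1.5) holds.

**Proposition 3.1.** *The $n$ coefficients of $\operatorname{Wr}_\omega$ at $\sigma^{2n-2},\dots,\sigma^0$ are algebraically independent. The algebra $\mathbb C[\Omega_\lambda]$ is free of rank $d_\lambda$ over the subalgebra they generate.*

*Proof.* Give weight $1$ to $\sigma$, weight $\lambda_a-j$ to the coefficient of $\sigma^{j-1}$ in $q_a$, and weight $\lambda_a+\lambda_b$ to the coordinate $w_{ab}(0)$. Then $w_{ab}$ has weight at most $\lambda_a+\lambda_b$. Its component of that weight is zero for $a\not\sim b$, while for $a\sim b$ it is
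$$\overline W_{ab}(\sigma)=w_{ab}(0)+\int_0^\sigma s\,q_a(-s)\,q_b(s)\,ds.\tag{3.2}$$
So the top components of our coefficients are, up to a common factor, the coefficients of $\det\overline W$. They have weights $2,4,\dots,2n$. The product of the weights of the coordinates is $2^nn!/d_\lambda$. It therefore suffices to show that these top components vanish simultaneously only at the origin. They then form a homogeneous regular sequence, and freeness passes from the graded algebra to the filtered one.

Suppose that $\det\overline W$ is a monomial in $\sigma$. Then so is the determinant of each block, and we may assume that there is one colour. Let $F$ be the span of the $q_a$. Regard $\overline W(\sigma)$ as a bilinear form on $F$, and let $F_0$ be the radical of the symmetric form $\overline W(0)$. Choose a basis of $F_0$ with distinct orders of vanishing $\nu_a-1$ at zero, and extend it to a basis of $F$.

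Divide the row and the column of the $a$-th basis vector of $F_0$ by $\sigma^{\nu_a}$, and put $\sigma=0$. The result is block diagonal. One block is a rescaled Cauchy matrix, and the other is the non-degenerate part of $\overline W(0)$. So $\det\overline W$ vanishes at zero to order exactly $2\sum\nu_a$.

Order the parts so that $\lambda_1>\dots>\lambda_l$. The $a$-th largest order of vanishing in $F$ is at most $\lambda_a-1$. Hence $\sum\nu_a=n$ forces $F_0=F$, and forces the orders of vanishing to coincide with the degrees. Then $F$ is spanned by monomials and $\overline W(0)=0$. $\square$

For one colour, $\det\overline W$ is in suitable coordinates the even Wronskian on the Lagrangian Grassmannian found by Purbhoo [Pu]. We will not use this fact.

To each point $\omega\in\Omega_\lambda$ attach the series
$$\psi_\omega(s,y)=1+s\sum_{m\ge1}y^m\,f(s+m)^T\,W(s+\tfrac12)^{-1}f(-s).\tag{3.3}$$

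**Proposition 3.2.** *The coefficients of $\psi_\omega(s,y)$ are polynomial functions of $\omega$, and they generate $\mathbb C[\Omega_\lambda]$.*

*Proof.* Write the entries of the column $s\,W(s+\frac12)^{-1}f(-s)$ as $\kappa_b^{-s}\gamma_b(s)$. Then
$$\sum_b\kappa_a^{-1/2}\kappa_b^{1/2}\,w_{ab}(s+\tfrac12)\,\gamma_b(s)=s\,q_a(-s).\tag{3.4}$$
By (3.1), the function $s^{\lambda_b}\gamma_b(s)$ is a power series in $s^{-1}$ over $\mathbb C[\Omega_\lambda]$. Its constant term $\gamma_b^0$ is determined by the equations $\sum_{b\sim a}\gamma^0_b/(\lambda_a+\lambda_b)=1$. They give, for each colour,
$$1-\sum_{\kappa_b=\kappa}\frac{\gamma^0_b}{x+\lambda_b}=\prod_{\kappa_b=\kappa}\frac{x-\lambda_b}{x+\lambda_b}.$$
So every $\gamma_b^0$ is a non-zero number. The coefficient of $y^m$ in (3.3) is
$$\sum_\kappa\kappa^m\,L_\kappa(s,s+m),\qquad\text{where}\quad L_\kappa(s,x)=\sum_{\kappa_b=\kappa}\gamma_b(s)\,q_b(x).\tag{3.5}$$
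This proves the first statement.

Let $\mathcal A$ be the subalgebra generated by the coefficients of $\psi_\omega$. The functions $\kappa^mm^j$ of $m\ge1$ are linearly independent. So by (3.5) every $L_\kappa(s,x)$ has coefficients in $\mathcal A$. Its coefficient at $x^{\lambda_b-1}$ is $\gamma_b(s)$, which therefore has coefficients in $\mathcal A$.

The coefficient of $L_\kappa$ at $s^{-\lambda_a}$ is $\gamma_a^0q_a(x)$ plus an $\mathcal A$-linear combination of the $q_b(x)$ with $\lambda_b<\lambda_a$. By induction, $q_a\in\mathcal A[x]$. Now (3.4) shows that $\sum_{b\sim a}w_{ab}(0)\gamma_b(s)$ has coefficients in $\mathcal A$. The same triangular argument gives $w_{ab}(0)\in\mathcal A$. $\square$

In this proof we divided only by non-zero constants, powers of the colours and differences of distinct colours. So the coordinates are polynomials in the coefficients of $\psi_\omega$, and these polynomials can be chosen *holomorphic in the numbers* $\log\kappa$, on the connected set where the colours are distinct.

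Write $\nu\subset\mu$ for inclusion of shapes, colour by colour.

**Corollary 3.3.** (a) *The series $\psi_\omega$ determines the shape $\lambda$ and the point $\omega\in\Omega_\lambda$.*

(b) *Let $\omega_1,\omega_2,\ldots\in\Omega_\mu$ and $\omega\in\Omega_\nu$. Suppose that $\psi_{\omega_k}\to\psi_\omega$ at each power of $y$, for all $s$ outside a countable set. Then $\nu\subset\mu$.*

*Proof.* The functions $\gamma_b$ of one colour are linearly independent. So the polynomials $L_\kappa(s,\cdot)$, for $s$ in any infinite set, span the same space as the $q_b$ of colour $\kappa$. The number of parts of $\lambda^\kappa$ exceeding $j$ is the dimension of this span modulo the polynomials of degree less than $j$. With Proposition 3.2 this gives (a).

In (b) the polynomials $L_\kappa(s,\cdot)$ converge, because they have bounded degree and depend linearly on finitely many terms of (3.3). The above dimensions cannot increase in the limit. $\square$

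## 4. Eigenvalues of the Bethe subalgebra

Call $z\in\mathbb C^n$ *regular* if the $z_i^2$ are distinct, none of them equals $0$ or $-\frac14$, and $\varphi(z_i,z_j)\ne0$ for $i\ne j$. Fix a regular $z$ and a common eigenvector of $H_1,\dots,H_n$. The eigenvalues $h_1,\dots,h_n$ are non-zero by (2.1).

In this section $\tau(y)$, $\tau(s,y)$ and $\psi(s,y)$ denote the eigenvalues on this vector. They are rational functions. By (2.6),
$$\tau(y)=\prod_\kappa(1-\kappa y)^{n_\kappa},\qquad\sum_\kappa n_\kappa=n.$$

Let $\xi_i$ and $\xi_{-i}$ be the roots of the equation $\xi(\xi-1)=z_i^2$, so that $\xi_i+\xi_{-i}=1$. A direct calculation gives
$$\frac{s(s-1)-z_i^2}{s(s+1)-z_i^2}=\prod_{k=\pm i}\frac{s-\xi_k}{s+\xi_k},\qquad \frac1{\varphi(z_i,z_j)}=\prod_{k=\pm i}\ \prod_{m=\pm j}\frac{\xi_k-\xi_m}{\xi_k+\xi_m}.\tag{4.1}$$
Let the indices now run through $1,-1,\dots,n,-n$ in this order. Define two antisymmetric matrices and a column by
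$$A_{ij}=\frac{\xi_i-\xi_j}{\xi_i+\xi_j},\qquad B_{ij}=\delta_{i,-j}\,\frac{\xi_i-\xi_j}{h_{|i|}},\qquad v(s)_i=\frac{s-\xi_i}{s+\xi_i}.$$
By regularity $A$ is defined and $B$ is invertible. Let $e$ be the column with all entries $1$. Put $K=(y^{-1}B-A)^{-1}$; this matrix is antisymmetric too.

We will use Schur's identity [M, Section III.8]. For an even number of variables it reads
$$\operatorname{Pf}\Bigl(\frac{x_i-x_j}{x_i+x_j}\Bigr)=\prod_{i<j}\frac{x_i-x_j}{x_i+x_j}.\tag{4.2}$$

**Lemma 4.1.** *We have $\operatorname{Pf}(B-yA)=\tau(y)\operatorname{Pf}B$ and $\psi(s,y)=1-e^TKv(s)$.*

*Proof.* Expand the Pfaffian of the sum $B-yA$. Only the principal submatrices of $A$ indexed by the sets $I\cup(-I)$ contribute, each with the sign plus. Now (4.1) and (4.2) give the first equality.

Next put two more variables $\infty$ and $s$ in front of the $\xi_i$. Enlarge $A$ accordingly, and enlarge $B$ by zeros. The same expansion shows that the enlarged Pfaffian equals $-y\,\tau(s,y)\operatorname{Pf}B$. By taking the Schur complement of the block $B-yA$, it also equals $-y\,(1-e^TKv(s))\operatorname{Pf}(B-yA)$. $\square$

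Put $y=\exp(-x)$, and let a prime denote the derivative in $x$. Define
$$\Psi_s(x)=y^s\,\psi(s,y),\qquad v_s(x)=y^s\,v(s)$$
for $s\ne-\xi_i$. Note that $\Psi_0=1$. The next lemma is a form of the bilinear identity of the BKP hierarchy.

**Lemma 4.2.** *For any two such values $s$ and $r$,*
$$\bigl(v_s^TKv_r\bigr)'=\Psi_s\Psi_r'-\Psi_r\Psi_s'-(s-r)\,y^{s+r}.\tag{4.3}$$

*Proof.* Let $X$ be the diagonal matrix with entries $\xi_i$, and put $d=Xe$. Then
$$XA+AX=de^T-ed^T,\qquad XB+BX=B,\qquad (X+s)\,v(s)=se-d.$$
For $D=y\,\partial_y=-\partial_x$ it follows that
$$DK=K\,y^{-1}B\,K=KX+XK+K(de^T-ed^T)K.$$
Write $\psi_s=1-e^TKv(s)$ and $\chi_s=s-d^TKv(s)$. Using the antisymmetry of $K$, we get
$$(D+s+r)\bigl(v(s)^TKv(r)\bigr)=s-r+\psi_s\chi_r-\psi_r\chi_s,$$
$$(D+s)\,\psi_s=\chi_s+(e^TKd)\,\psi_s .$$
Eliminate $\chi_s$ and $\chi_r$ from the first equality by the second. The terms with $e^TKd$ cancel. Multiplying by $-y^{s+r}$ gives (4.3). $\square$

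**Proposition 4.3.** *There are a shape $\mu$ with $|\mu^\kappa|=n_\kappa$ and a point $\omega\in\Omega_\mu$ lying over $z$, such that $\psi=\psi_\omega$.*

*Proof.* We construct $f$, then $W$, and then compute the size of $\mu$.

On Laurent series at $x=\log\kappa$ consider the antisymmetric form $\langle\Lambda,\Lambda_1\rangle=\operatorname{Res}\Lambda\,d\Lambda_1$. Let $\mathcal L_\kappa$ be the span of the expansions of all the $\Psi_s$. A derivative has no residue, so (4.3) shows that $\mathcal L_\kappa$ is isotropic. Let $\mu^\kappa$ be the set of positive pole orders which occur in $\mathcal L_\kappa$. These orders do not exceed $n_\kappa$, so we obtain a shape $\mu$.

The polar part of a series $\Lambda$ is encoded by the function
$$f_\Lambda(\sigma)=\operatorname{Res}\,\exp(\sigma x)\,\Lambda(x)\,dx.$$
It equals $\kappa^\sigma$ times a polynomial whose degree is one less than the pole order. For each part $\mu_a$ choose $\Lambda_a\in\mathcal L_{\kappa_a}$ of that pole order, so that the functions $f_a=f_{\Lambda_a}$ are normalised as in Section 3. Put
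$$\Phi_b(s)=\sum_{m\ge1}f_b(s+m)\,y^{s+m}.$$
This is $y^s$ times a rational function of $y$. That function vanishes at $0$, is bounded at $\infty$, and has its only pole at $\kappa_b^{-1}$.

At $x=\log\kappa_b$ the function $\Phi_b(s)$ has the same polar part as $\Lambda_b$. Indeed, if $f_b(\sigma)$ is replaced by $\exp(\theta\sigma)$, the sum has polar part $(x-\theta)^{-1}$ at $\theta$, which is encoded by $\exp(\theta\sigma)$. The general case follows by differentiation in $\theta$.

The function $\psi(s,y)$ equals $1$ at $y=0$, is bounded at $y=\infty$, and has poles in $y$ only at the points $\kappa^{-1}$. Matching the polar parts, we therefore get
$$\Psi_s=y^s+\sum_bc_b(s)\,\Phi_b(s)\tag{4.4}$$
for some numbers $c_b(s)$.

Now define
$$W_{ab}(s+\tfrac12)=-\langle\Phi_b(s),\Lambda_a\rangle,$$
where the residue is taken at $\log\kappa_a$. This function is $\kappa_a^{-s}\kappa_b^s$ times a polynomial. We have
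$$\Phi_b(s-1)-\Phi_b(s)=f_b(s)\,y^s,\qquad\langle y^s,\Lambda_a\rangle=s\,f_a(-s).$$
These two equalities give the difference equation in (1.4).

To check the symmetry, let $a\sim b$ and write $\Phi_a=\Phi_a(-\frac12)$. The form $\Phi_b\,d\Phi_a$ is rational in $y$ and regular at $0$ and $\infty$. It has only one pole, so $\langle\Phi_b,\Phi_a\rangle=0$. Also $\langle\Lambda_b,\Lambda_a\rangle=0$, and the differences $\Lambda_a-\Phi_a$ are regular. Hence
$$0=\langle\Lambda_b-\Phi_b,\ \Lambda_a-\Phi_a\rangle=W_{ab}(0)-W_{ba}(0).$$
Thus $\omega=(f,W)$ belongs to $\Omega_\mu$. Pairing (4.4) with each $\Lambda_a$ and using isotropy, we get $W(s+\frac12)\,c(s)=s\,f(-s)$. So $\psi=\psi_\omega$.

By (2.8), the coefficient of $y$ in $\psi$ has poles at all the $2n$ roots of the equations $s(s+1)=z_i^2$. By (3.3), the product in (1.5) must then divide $\det W$. Hence $|\mu|\ge n$. It remains to prove that $|\mu^\kappa|\le n_\kappa$, for then all these inequalities are equalities and (1.5) holds.

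Consider only the $\Lambda_a$ of colour $\kappa$. If their number is odd, add to them $\Psi_0=1$, with pole order $0$. Each $\Lambda_a$ is a linear combination of some $\Psi_s$. Let $u_a$ be the same combination of the $v_s$; it is a holomorphic column. Put $\zeta=x-\log\kappa$, and let $\ell_a\zeta^{-\mu_a}$ be the leading term of $\Lambda_a$. Integrating (4.3), we get for $a\ne b$
$$u_a^TKu_b=-\ell_a\ell_b\,\frac{\mu_a-\mu_b}{\mu_a+\mu_b}\,\zeta^{-\mu_a-\mu_b}\,\bigl(1+O(\zeta)\bigr),$$
while $u_a^TKu_a=0$. By (4.2), the determinant of the matrix $(u_a^TKu_b)$ has a pole of order exactly $2|\mu^\kappa|$.

By the Cauchy–Binet formula, this determinant is a combination of minors of $K$ with holomorphic coefficients. Up to sign, each minor of $K$ is a minor of $K^{-1}$ divided by $\det K^{-1}$. By Lemma 4.1 the last determinant vanishes to order $2n_\kappa$. Therefore $|\mu^\kappa|\le n_\kappa$. $\square$

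## 5. Spectrum of the spin chain

Let $N_\kappa$ be the number of indices $a>0$ with $g_a=\kappa$. The centraliser of $G$ in $\mathfrak q_N$ is the direct sum of the $\mathfrak q_{N_\kappa}$. Its action on $V^{\otimes n}$ supercommutes with all the $P_{ij}$, $J_i$ and $G_i$. We need the following known facts, applied to each colour separately.

By Sergeev's duality [S], this action is semisimple. Its isotypic components $V_\lambda$, with parity shifts identified, are labelled by the shapes of size $n$ in which each $\lambda^\kappa$ has at most $N_\kappa$ parts. The character of the simple module is proportional to $Q_\lambda=\prod_\kappa Q_{\lambda^\kappa}$, where $Q_{\lambda^\kappa}$ is the Schur $Q$-function in $N_\kappa$ variables. By the Pieri rule and Schur's formula for the number of shifted tableaux [M, Section III.8], the character of $V_\lambda$ is $d_\lambda Q_\lambda$. Moreover, $V_\lambda\cap(V_\nu\otimes V)\ne0$ whenever $\nu$ is obtained from $\lambda$ by deleting a box.

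Let $\Pi_{ij}$ be the spectral projection onto the kernel of $G_i-G_j$. The Jucys–Murphy operators
$$x_i=\sum_{j<i}\Pi_{ij}\,(1+J_iJ_j)\,P_{ij}$$
commute with each other and with $G_1,\dots,G_n$. Their spectrum is known from [N1]. In any joint eigenvalue on $V_\lambda$, the values of the $n$ pairs $(G_i,x_i^2)$ are, in some order, the pairs
$$\bigl(\kappa_a,\ c(c+1)\bigr),\qquad 1\le a\le l,\quad 0\le c<\lambda_a.\tag{5.1}$$
In particular, this eigenvalue determines $\lambda$.

For $z\in\mathbb C^n$ let $\mathcal O_\lambda(z)$ be the quotient of $\mathbb C[\Omega_\lambda]$ by the relations (1.5). It has dimension $d_\lambda$ by Proposition 3.1. The *multiplicity* $m(\omega)$ of a point lying over $z$ is the dimension of the corresponding local factor of $\mathcal O_\lambda(z)$.

**Theorem 5.1.** *Let $V_\lambda$ be any isotypic component of $V^{\otimes n}$.*

(a) *The image of $\mathrm B$ in $\operatorname{End}(V_\lambda)[z_1,\dots,z_n]$ is isomorphic to $\mathbb C[\Omega_\lambda]$. Under this isomorphism $\psi(s,y)$ corresponds to $\psi_\omega(s,y)$, and $\prod_i(\sigma^2-z_i^2-\frac14)$ corresponds to $\operatorname{Wr}_\omega(\sigma)$.*

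(b) *For every $z\in\mathbb C^n$, the map $\omega\mapsto\psi_\omega$ is a bijection from the points of $\Omega_\lambda$ lying over $z$ to the joint eigenvalues of $\mathrm B$ on $V_\lambda$. The eigenvalue of $t(u)$ is* (1.6)*. The generalised eigenspace of $\mathrm B$ has character $m(\omega)\,Q_\lambda$.*

(c) *Suppose that all $z_i\ne0$, and that equal numbers among $z_1^2,\dots,z_n^2$ occupy consecutive places. Then $V_\lambda$ is a free $\mathcal O_\lambda(z)$-module. In particular, the image of $\mathrm B$ in $\operatorname{End}(V_\lambda)$ is isomorphic to $\mathcal O_\lambda(z)$.*

(d) *Suppose that all $|g_a|=1$, and that all the $z_i$ are imaginary and non-zero. Then $\mathrm B$ is diagonalisable on $V_\lambda$. Exactly $d_\lambda$ points of $\Omega_\lambda$ lie over $z$, and each has multiplicity one.*

Before proving the theorem we must identify the shape $\mu$ in Proposition 4.3. This takes two propositions. The word *generic* will refer to a non-empty Zariski open set of regular points.

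**Proposition 5.2.** *For generic $z$, the joint spectra of $H_1,\dots,H_n$ on different components $V_\lambda$ are disjoint. If $\lambda$ consists of the single part $3$, there are at least four joint eigenvalues on $V_\lambda$.*

*Proof.* Send $z_n,z_{n-1},\dots,z_1$ to infinity one after another. After the first $n-i$ steps, $H_i$ becomes
$$G_iR_{i1}\cdots R_{i,i-1}=G_i\Bigl(1-z_i^{-1}\sum_{j<i}(1+J_iJ_j)P_{ij}+O(z_i^{-2})\Bigr).$$
So the iterated limit of $H_i$ is $G_i$.

Let $p$ be the minimal polynomial of $G$. The first order term of $p(H_i)$ has no blocks between distinct eigenspaces of $G_i$, because $p$ vanishes at both eigenvalues. So the iterated limit of $z_i\,p(H_i)$ is $-G_i\,p'(G_i)\,x_i$. Here $G_i\,p'(G_i)$ is invertible.

Take a generic linear combination of the operators $H_i$ and $z_i\,p(H_i)$. Its limit separates the joint eigenvalues of the $G_i$ and $x_i$. By (5.1) this limit has disjoint spectra on different $V_\lambda$. For the single part $3$, conjugation by $J_2$ and $J_3$ shows that all four values $(\pm\sqrt2,\pm\sqrt6)$ of $(x_2,x_3)$ occur. Having disjoint spectra, and having at least four eigenvalues, are Zariski open conditions. So they hold for generic $z$. $\square$

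**Proposition 5.3.** *For generic $z$, every joint eigenvalue of $\mathrm B$ on $V_\lambda$ equals $\psi_\omega$ for a point $\omega\in\Omega_\lambda$ lying over $z$.*

*Proof.* Increasing the numbers $N_\kappa$ embeds $V_\lambda$ into the component with the same label, by (5.1), and respects the operators $H_i$. So assume that all $N_\kappa\ge n$. Then every shape of size $n$ occurs.

For shapes $\lambda,\mu$ of size $n$, consider the points $\omega\in\Omega_\mu$ which lie over a regular $z$ and for which $\psi_\omega$ is an eigenvalue on $V_\lambda$. By (2.3), this condition does not depend on the choice of $z$ under $\omega$. These points form a constructible subset of $\Omega_\mu\cong\mathbb C^n$. Either the subset or its complement has dimension less than $n$. So for generic $z$ the subset contains either all the points over $z$ or none of them. In the first case write $\lambda\to\mu$.

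By Proposition 4.3, each $\lambda$ has at least one such $\mu$. By Proposition 5.2, each $\mu$ has at most one such $\lambda$. Therefore $\lambda\to\mu$ is a permutation of the shapes of size $n$. It preserves the numbers $|\lambda^\kappa|$, so it is the identity for $n=1$. We show by induction that it is always the identity.

Let $\lambda\to\mu$, and let $\nu$ be obtained from $\lambda$ by deleting a box. Fix generic $z_1,\dots,z_{n-1}$ and let $z_n\to\infty$. Then $H_1,\dots,H_{n-1}$ tend to the corresponding operators of the chain of length $n-1$, and $H_n$ tends to $G_n$. These limits preserve the non-zero space $V_\lambda\cap(V_\nu\otimes V)$. Take their joint eigenvalue on that space. It is a limit of joint eigenvalues of $H_1,\dots,H_n$ on $V_\lambda$.

In this limit both sums (2.5) become the sums for the shorter chain, multiplied by one and the same factor $1-\kappa y$. So the eigenvalues of $\psi$ converge to an eigenvalue for the shorter chain on $V_\nu$. By the induction hypothesis and Corollary 3.3(b), we get $\nu\subset\mu$.

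Thus every shape immediately below $\lambda$ is also below $\mu$. Our permutation has finite order, so $\lambda$ and $\mu$ have the same shapes immediately below them. If there are at least two of these, their union is both $\lambda$ and $\mu$.

Suppose that there is only one such shape $\nu$. Then $\lambda$ and $\mu$ involve one and the same colour, and the parts of each are consecutive integers. If the parts of $\nu$ are not consecutive, both are obtained by increasing the last part of $\nu$. Otherwise each of them is either $(n)$, with $\nu=(n-1)$, or $(k,k-1,\dots,1)$, with $\nu=(k,\dots,2)$. So $\lambda=\mu$, unless the permutation exchanges $(3)$ and $(2,1)$. That is excluded by Proposition 5.2, since $d_{(2,1)}=2$. $\square$

*Proof of Theorem 5.1.* (a) Give $V^{\otimes n}$ the Hermitian product for which the standard basis is orthonormal. The operators $P_{ij}$ and $P_{ij}J_iJ_j$ are self-adjoint. For imaginary regular $z$, it follows from (2.1) that $R_{ij}$ is a multiple of a unitary operator. If all $|g_a|=1$, the $H_i$ are then commuting normal operators. Hence the coefficients of $\psi$ act by normal operators. By continuity this remains true for all imaginary $z$.

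Express the coordinates on $\Omega_\lambda$ through the coefficients of $\psi_\omega$, as explained after Proposition 3.2. Substitute for these the coefficients of $\pi_n(\psi)$. This defines a homomorphism
$$\rho:\mathbb C[\Omega_\lambda]\to\operatorname{End}(V_\lambda)[z]$$
which is holomorphic in the numbers $\log\kappa$. We claim that
$$\rho(\psi_\omega)=\pi_n(\psi)|_{V_\lambda},\qquad\rho(\operatorname{Wr}_\omega)=\prod_i\bigl(\sigma^2-z_i^2-\tfrac14\bigr).\tag{5.2}$$
Let the $\log\kappa$ be imaginary, and let $z$ be imaginary and generic. Then all the operators are simultaneously diagonalisable, and (5.2) holds on each eigenvector by Proposition 5.3. The coefficients in (5.2) are polynomial in $z$ and holomorphic in the $\log\kappa$. So (5.2) always holds. In particular, the image of $\rho$ is the image of $\mathrm B$.

Let $\mathcal Z$ be the algebra of symmetric polynomials in $z_1^2,\dots,z_n^2$. By (5.2) we may identify it with the subalgebra in Proposition 3.1. The module $V_\lambda[z]$ is free of finite rank over $\mathcal Z$. So it is a maximal Cohen–Macaulay module over the polynomial algebra $\mathbb C[\Omega_\lambda]$. By the Auslander–Buchsbaum formula it is projective, of constant positive rank. Hence $\rho$ is injective.

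(b) Let $U$ be a weight subspace of $V_\lambda$. It is preserved by $\rho$ and by all the $S_i$ and $J_i$, and $U[z]$ is also projective of constant rank. Reduce $U[z]$ modulo the maximal ideal of $\mathcal Z$ at a regular point. We get a free $\mathcal O_\lambda(z)$-module. It is the direct sum of the specialisations of $U[z]$ at the $2^nn!$ signed permutations of $z$. By (2.3) these summands are isomorphic. So each is free, of rank $k=\dim U/d_\lambda$.

Hence for $b\in\mathbb C[\Omega_\lambda]$, the characteristic polynomial of $\rho(b)$ on $U$ is the $k$-th power of the characteristic polynomial of $b$ on $\mathcal O_\lambda(z)$. Both sides are polynomial in $z$, by Proposition 3.1. So this holds for every $z$.

Choose $b$ separating the points over $z$. We see that the generalised eigenspace of $\omega$ in $U$ has dimension $k\,m(\omega)$. Summing over the weights gives the character $m(\omega)\,Q_\lambda$. Distinct points give distinct eigenvalues by Corollary 3.3(a). The formula (1.6) follows from (2.8) and (3.3), with $\sigma=s+\frac12$.

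(c) Conjugating by some of the $J_i$, we may assume that $z_i^2=z_j^2$ implies $z_i=z_j$. The stabiliser of $z$ among the signed permutations is then a group $\mathfrak S$ generated by adjacent transpositions. The reduction of $V_\lambda[z]$ modulo the maximal ideal of $\mathcal Z$ is projective over $\mathcal O_\lambda(z)$. It has the direct summand $V_\lambda\otimes C$, where $C$ is the coinvariant algebra of $\mathfrak S$ in the local coordinates at our point.

For $(i,i+1)\in\mathfrak S$, the product $S_i(z)S_i(z^{(i)})$ is a scalar function. It is symmetric in $z_i,z_{i+1}$ and equals $1$ at our point. Let $\widetilde S_i$ be $S_i$ divided by the square root of this function which takes the value $1$ there. By the Yang–Baxter equation, the operators
$$F(z)\mapsto\widetilde S_i(z)\,F(z^{(i)})$$
define an action of $\mathfrak S$ on $V_\lambda\otimes C$. By (2.3) it commutes with $\mathcal O_\lambda(z)$. So the invariants form a direct summand, which is projective.

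Filter $C$ by the powers of its maximal ideal. Since $\widetilde S_i=1$ at our point, $\mathfrak S$ acts on the associated graded space through $C$ alone. There it has invariants only in degree zero. So evaluation at our point maps the invariants isomorphically onto $V_\lambda$. Thus $V_\lambda$ is projective. By (b) its rank is the same at all the points over $z$, so it is free.

(d) We saw in (a) that $\mathrm B$ is generated by commuting normal operators, so it is diagonalisable. The algebra $\mathcal O_\lambda(z)$ does not depend on the order of the $z_i$. Order them as in (c). Then $\mathcal O_\lambda(z)$ is isomorphic to a diagonalisable algebra of operators, and has no nilpotents. $\square$

Let us now rewrite the answer in nested form.

**Corollary 5.4.** *For each eigenvalue on $V_\lambda$ there are polynomials $r_1,\dots,r_l$ and even polynomials $p_0=1,p_1,\dots,p_l$ with the following properties. The degree of $p_a$ is $2(\lambda_1+\dots+\lambda_a)$, the polynomial $p_l$ is the right-hand side of* (1.5)*, and*
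$$p_a(\sigma+\tfrac12)\,p_{a-1}(\sigma-\tfrac12)-p_a(\sigma-\tfrac12)\,p_{a-1}(\sigma+\tfrac12)=\sigma\,r_a(\sigma)\,r_a(-\sigma).\tag{5.3}$$
*Put $k_a(\sigma)=\kappa_a\,r_a(\frac12+\sigma)\,r_a(\frac12-\sigma)$. Then $p_a$ divides $k_ap_{a+1}+k_{a+1}p_{a-1}$ for $0<a<l$, and the eigenvalue of $t(u)$ is*
$$-u\sum_{a=1}^l\frac{k_a(\sigma)}{p_{a-1}(\sigma)\,p_a(\sigma)},\qquad\sigma^2=u^2+\tfrac14.\tag{5.4}$$

*Proof.* Let $p_a$ be the leading principal minor of $W$ of order $a$. Take the leading $a\times a$ submatrix of $W(\sigma\pm\frac12)$ and replace its last row by $(f_1(\sigma),\dots,f_a(\sigma))$. By (1.4) the determinant does not depend on the sign. Write it as $\kappa_a^\sigma r_a(\sigma)$. Replacing instead the last column by the entries of $f(-\sigma)$ gives $\kappa_a^{-\sigma}r_a(-\sigma)$, by the symmetry of $W$.

For a row $\alpha$ and a column $\beta$, Gauss decomposition gives
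$$\alpha\,W^{-1}\beta=\sum_a\frac{\alpha_{(a)}\,\beta_{(a)}}{p_{a-1}\,p_a}.$$
Here $\alpha_{(a)}$ and $\beta_{(a)}$ are the minor $p_a$ with its last row replaced by $\alpha$, or its last column replaced by $\beta$. Applied to (1.6), this gives (5.4). The sum of the first $a$ terms becomes a polynomial on multiplication by $p_a$. Subtracting the sums for $a+1$ and $a-1$ gives the divisibility.

The difference in (1.4) has rank one, so the same formula yields
$$\frac{p_a(\sigma+\frac12)}{p_a(\sigma-\frac12)}=1+\sigma\sum_{b\le a}\frac{r_b(\sigma)\,r_b(-\sigma)}{p_{b-1}(\sigma-\frac12)\,p_b(\sigma-\frac12)}.$$
Subtracting these equalities for $a$ and $a-1$ gives (5.3). $\square$

Next consider the homogeneous chain, where $G=1$, $n\ge2$ and all the $z_i$ equal $z\ne0$. Write (1.6) as $-u\,M_\omega(u^2)/(u^2-z^2)^n$, where $M_\omega$ is a polynomial.

**Corollary 5.5.** *The eigenvalues of the Hamiltonian* (1.3) *on $V_\lambda$ are the numbers*
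$$\frac{n-2}{2z}-2z\,\frac{M_\omega'(z^2)}{M_\omega(z^2)},$$
*where $\omega\in\Omega_\lambda$ solves $\operatorname{Wr}_\omega=(\sigma^2-z^2-\frac14)^n$. For imaginary $z$ there are exactly $d_\lambda$ solutions, and $V_\lambda$ is the direct sum of the corresponding spaces of eigenvectors, each of character $Q_\lambda$.*

*Proof.* We have
$$(z-u)\,R(u,z)=P\Bigl(1-(u-z)\Bigl(P+\frac{J_1J_2}{u+z}\Bigr)\Bigr).$$
So at $u=z$ the operator $(z-u)^nt(u)$ is the cyclic shift, and its logarithmic derivative is $-\mathsf H$. Now apply Theorem 5.1(b) and (d). $\square$

The classical $r$-matrix of [N2, Section 1] gives the Gaudin Hamiltonians
$$\Gamma_i=\sum_{j\ne i}\Bigl(\frac{P_{ij}}{z_i-z_j}-\frac{P_{ij}J_iJ_j}{z_i+z_j}\Bigr).$$

**Corollary 5.6.** *Let $G=1$, and let the $z_i^2$ be distinct and non-zero. The joint eigenvalues $(\eta_1,\dots,\eta_n)$ of the $\Gamma_i$ on $V_\lambda$ are given by*
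$$\sum_i\frac{4\eta_i}{z_i^2-\sigma^2}=f'(\sigma)^T\,\overline W(\sigma)^{-1}f(-\sigma)+f(\sigma)^T\,\overline W(\sigma)^{-1}f'(-\sigma),$$
*where $\overline W$ is defined by* (3.2)*, and $\omega$ runs through the points of $\Omega_\lambda$ at which $\det\overline W$ is proportional to $\prod_i(\sigma^2-z_i^2)$.*

*Proof.* Replace $z$ and $\sigma$ by $z/\varepsilon$ and $\sigma/\varepsilon$, and rescale the coordinates on $\Omega_\lambda$ according to their weights. Then $H_i=1-\varepsilon\Gamma_i+O(\varepsilon^2)$, while $W$ becomes $W_\varepsilon=\overline W+O(\varepsilon^2)$. By the proof of Proposition 3.1, the solutions of (1.5) form a finite flat family in $\varepsilon$. So their limits are exactly the points in the statement.

By (1.6) and (2.4), the eigenvalues $h_i$ of the $H_i$ satisfy
$$\sum_i\frac{2h_i}{\sigma^2-z_i^2-\varepsilon^2/4}=f(\tfrac\varepsilon2+\sigma)^T\,W_\varepsilon(\sigma)^{-1}f(\tfrac\varepsilon2-\sigma).$$
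The same sum with every $h_i$ replaced by $1$ equals
$$\sigma^{-1}\operatorname{tr}\bigl(W_\varepsilon^{-1}W_\varepsilon'\bigr)=f(\sigma)^T\,W_\varepsilon(\sigma)^{-1}f(-\sigma)+O(\varepsilon^2).$$
Subtract, divide by $\varepsilon$, and let $\varepsilon\to0$. $\square$

By Theorem 2.3 the algebra $\mathrm B$ acts on every representation of $\mathrm Y(\mathfrak q_N)$. The irreducible representations constructed in [N2, Section 5] are, up to parity, quotients of the chains considered here, by [N2, Corollary 5.4]. So all their eigenvalues have the form (3.3). Our method does not decide which solutions of (1.5) belong to a given quotient, and it gives no closed formula for the eigenvectors. Both questions remain open.
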